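\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}

\newcommand{\bprf}{\noindent{\it Proof.~}}
\newcommand{\eprf}{\hfill $\square$ \bigskip\par}
\newcommand{\pitr}{\mathbb{P}_3}
\newcommand{\piu}{\mathbb{P}_1}
\newcommand{\ci}{\mathbb{C}}
\newcommand{\zet}{\mathbb{Z}}
\newcommand{\st}[1]{\par\medskip\noindent{\bf #1}\ }

\begin{document}

\begin{center}
{\Large Pencils of surfaces with many nodes in $\pitr$}\\[0.3cm]
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\paragraph{0. Introduction.}
A binary cubic form is determined up to a scalar by its three roots, so the points of $\pitr=\pitr(\ci)$ are the unordered triples $a_1+a_2+a_3$ of points of $\piu$. If $\varphi$ is a rational function of degree $n$ in one variable, then
\[
\varphi(a_1)\,\varphi(a_2)\,\varphi(a_3)=\lambda
\]
is a pencil of surfaces of degree $n$. Replacing suitable coordinates of $\pitr$ by their squares, we get a second pencil, of degree $2n$.

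In this note we take for $\varphi$ a function branched only over $\infty$ and the three cube roots of unity. Such functions are constructed in section {\bf 1.} In sections {\bf 4.} and {\bf 5.} we find all the singular points of the surfaces with $\lambda\neq0,\infty$ and show that they are nodes (ordinary double points). We count them in section {\bf 6.} For $\lambda=1$ the result is the following.

\st{Theorem.} {\it For each $d\geq 2$ there is a surface of degree $d$ in $\pitr$ with exactly $N(d)$ nodes and no other singularities, where}
\[
N(d)=\left\{
\begin{array}{ll}
\frac{1}{16}(7d^3-20d^2+48d-64),& d\equiv 0 \bmod 4,\\[1ex]
\frac{1}{16}(7d^3-20d^2+44d-48),& d\equiv 2 \bmod 4,\\[1ex]
\frac{1}{16}(7d^3-23d^2+33d-17),& d \mbox{ odd}.
\end{array}\right.
\]
{\it In particular there is a surface of degree $12$ with $608$ nodes.}

\medskip\noindent
Let $\mu(d)$ be the largest number of nodes on a surface of degree $d$ in $\pitr$ without other singularities. The first new lower bounds are:

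\renewcommand{\arraystretch}{1.3}
\begin{center}
\begin{tabular}{l||cccccc|c}
$d$&11&12&13&14&15&16&$d\to\infty$\\
\hline
earlier lower bound&425&600&732&949&1162&1450&$\sim\frac{5}{12}d^3$\\
$N(d)$&\bf 430&\bf 608&\bf 744&\bf 991&\bf 1183&\bf 1516&$\sim\frac{7}{16}d^3$\\
Miyaoka's upper bound&488&645&832&1051&1306&1600&$\sim\frac{4}{9}d^3$
\end{tabular}
\end{center}
\renewcommand{\arraystretch}{1.0}

\noindent
The theorem is related to earlier work as follows:
\begin{enumerate}
\item In degree $12$ the record was held by the surface with $600$ nodes in the bi-icosahedral pencil of A.~Sarti \cite{sarti}. That surface had been announced by V.~Goryunov and improved the $576$ nodes of Krei\ss\ \cite{kreiss}. Together with Miyaoka's bound $\mu(d)\leq\frac49d(d-1)^2$ \cite{miyaoka} we now have
\[
608\leq\mu(12)\leq 645.
\]
Section {\bf 7.} contains an equation of the new surface with integer coefficients.

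\item For general $d$ the best construction was that of S.~V.~Chmutov \cite{chmutov} from 1992, with $\frac{5}{12}d^3+O(d^2)$ nodes. For $d$ divisible by three J.~G.~Escudero \cite{escudero} added $\lfloor\frac{d-1}{2}\rfloor$ nodes (see \cite{escudero2} for a recent list of references). The number $N(d)$ exceeds these bounds for every $d\geq 11$, cf.\ {\bf (8.1)}, and
\[
\frac{7}{16}\leq\liminf_{d\to\infty}\frac{\mu(d)}{d^3}\leq\limsup_{d\to\infty}\frac{\mu(d)}{d^3}\leq\frac49 .
\]
The gap between the two constants drops from $\frac1{36}$ to $\frac1{144}$. For $d\leq 10$ the records do not change (cf.\ \cite{barth}, \cite{endrass}, \cite{labs}).

\item The tools are classical. Matching the critical values of functions which have few of them is Chmutov's idea; he adds a Chebyshev polynomial to a folding polynomial in two variables. Two devices are due to B.~Segre \cite{segre1}, \cite{segre2} (cf.\ also \cite{cc}): the pencil spanned by a union of planes and a double surface, and the squaring of the coordinates. Our functions come from the construction of Latt\`es (cf.\ \cite{milnor}), and symmetric products of such maps are studied in complex dynamics (cf.\ \cite{ghk}). The new step is to multiply the values of one such function on the symmetric product, with finite critical values which form a group.
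\end{enumerate}

\noindent
We determine neither $\mu(12)$ nor the asymptotic behaviour of $\mu(d)$, and we make no claim about real nodes. In {\bf (8.2)} we prove that $\frac7{16}$ is the best constant for pencils of the kind considered here. No proof needs a computer.

\paragraph{1. Rational functions.}
Let $\varphi:\piu\to\piu$ have degree $n\geq1$. We write $k_a$ for its ramification index at $a$, and $R$ for the set of points with $k_a>1$.

\st{(1.1) Definition.} Let $B\subseteq\piu$ be empty or consist of four points. The pair $(\varphi,B)$ is {\it admissible} if
\begin{itemize}
\item $k_a\leq 2$ for all $a$, and the zeros of $\varphi$ are simple,
\item $B$ contains no point of $R$ and no zero of $\varphi$.
\end{itemize}
The points of $R\cup B$ are called {\it marked}. A marked point $a$ has {\it weight} $w(a)=2$ if $a\in R$, and $w(a)=1$ if $a\in B$.

\medskip\noindent
Put $\omega:=e^{2\pi i/3}$ and $\Sigma:=\{\infty,1,\omega,\omega^2\}$.

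\st{(1.2)} {\it For each $n\geq1$ there is a rational function $\varphi_n$ of degree $n$ such that}\\
(a) {\it all ramification indices are at most two and all branch values lie in $\Sigma$,}\\
(b) {\it the set $B_n$ of unramified points in $\varphi_n^{-1}(\Sigma)$ has four elements,}\\
(c) {\it for $n$ even $B_n$ contains no pole, and for $n$ odd it contains exactly one point over each value in $\Sigma$.}

\medskip
\bprf
Let $\Lambda=\zet\alpha+\zet\beta$ be the lattice whose Weierstra\ss\ function satisfies $\wp'^2=4(\wp^3-1)$. Then $\wp^{-1}(\Sigma)=\frac12\Lambda$. Let $\wp_n$ be the Weierstra\ss\ function of the sublattice $\Lambda_n=\zet n\alpha+\zet\beta$. The function $\wp(z+\frac\alpha2)$ is even, and it is elliptic of order $2n$ for $\Lambda_n$. Hence
\[
\wp(z+\tfrac{\alpha}{2})=\varphi_n(\wp_n(z))
\]
with a rational function $\varphi_n$ of degree $n$. The left side has local degree two on $\frac12\Lambda$ and one elsewhere. The function $\wp_n$ has local degree two on $\frac12\Lambda_n$ and one elsewhere. So $\varphi_n$ has index two at $\wp_n(z)$ for $z\in\frac12\Lambda\setminus\frac12\Lambda_n$, and index one at all other points. This gives (a) and (b), with $B_n=\wp_n(\frac12\Lambda_n)$.

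If $n$ is even, no $z\in\frac12\Lambda_n$ satisfies $z+\frac\alpha2\in\Lambda$, so $B_n$ contains no pole. If $n$ is odd, each of the four fibres over $\Sigma$ contains an odd number of simple points, hence exactly one by (b).
\eprf

\noindent
Since $0\notin\Sigma$, both $(\varphi_n,\emptyset)$ and $(\varphi_n,B_n)$ are admissible.

\paragraph{2. Equations of the pencils.}
We identify the cubic form $g(u,v)=\prod_{i=1}^3(v_iu-u_iv)$, taken up to a scalar, with the divisor $D=a_1+a_2+a_3$, where $a_i=(u_i:v_i)$. For $a\in\piu$, evaluation of $g$ at a fixed representative of $a$ is a linear form $\ell_a$ on $\pitr$. It defines the plane
\[
H_a=\{D\in\pitr~|~a\in D\}.
\]
For four distinct points $a$ the forms $\ell_a$ are linearly independent, because a non-zero cubic has at most three roots.

For a binary form $p$ of degree $n$ the resultant
\[
S_p(g):=\prod_{i=1}^3p(u_i,v_i)
\]
is a form of degree $n$ in the coefficients of $g$. Up to a non-zero constant it is the product of the $\ell_a$, where $a$ runs through the roots of $p$ with multiplicities. If $\varphi=p/q$ with coprime forms $p,q$ of degree $n$, then
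\[
\Phi:=S_p/S_q=\varphi(a_1)\varphi(a_2)\varphi(a_3).
\]

Let now $(\varphi,B)$ be admissible. We define a map $\pi:\pitr\to\pitr$. If $B=\emptyset$, it is the identity. If $B=\{b_0,b_1,b_2,b_3\}$, it sends $(y_0:y_1:y_2:y_3)$ to the cubic $g$ with
\[
\ell_{b_j}(g)=y_j^2,\qquad j=0,1,2,3.
\]
The surfaces which we study are
\[
F(\lambda):\quad (S_p-\lambda S_q)\circ\pi=0,\qquad\lambda\in\ci^*.
\]
Their degree is $d=n$ in the first case and $d=2n$ in the second.

\st{(2.1)} {\it If $|B|=4$ and $D$ contains exactly $j$ distinct points of $B$, then $\pi^{-1}(D)$ has $2^{3-j}$ points.}

\medskip
\bprf
Exactly $4-j\geq1$ of the coordinates $y_i$ are different from zero. Their signs can be chosen freely, up to a common sign.
\eprf

\paragraph{3. Local coordinates.}
Write $D=\sum m_a\,a$ with distinct points $a$, and choose a local coordinate $t_a$ centered at each of them. A divisor near $D$ has $m_a$ points near $a$. Let
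\[
e_{a,1},\ldots,e_{a,m_a}
\]
be the elementary symmetric functions of the values of $t_a$ at these points. The three functions $e_{a,i}$ are the usual local coordinates of the symmetric product $\pitr$, centered at $D$. The plane $H_a$ has the local equation $e_{a,m_a}=0$. So in an affine chart $\ell_a$ is a unit times $e_{a,m_a}$ if $a\in D$, and it is a unit if $a\notin D$.

\st{(3.1)} {\it Let $\pi(y)=D$. We get local coordinates centered at $y$ by pulling back the $e_{a,i}$ and replacing $e_{b,m_b}$ by a square root $z_b$, for each point $b$ of $B$ contained in $D$.}

\medskip
\bprf
We may assume that $|B|=4$ and $b_0\notin D$. In the charts $y_0=1$ and $\ell_{b_0}=1$ the map is $(y_1,y_2,y_3)\mapsto(y_1^2,y_2^2,y_3^2)$. In the variables with $b_j\notin D$ it is locally invertible. So near $y$ the map $\pi$ is the covering obtained by extracting the square roots of the $\ell_b$ with $b\in B$, $b\in D$. A unit has a holomorphic square root, so we may use $e_{b,m_b}$ instead of $\ell_b$.
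\eprf

\paragraph{4. Base locus.}
We fix an admissible pair, a number $\lambda\in\ci^*$ and a point $y\in F(\lambda)$, and we put $D:=\pi(y)$. Either both $S_p$ and $S_q$ vanish at $D$, or neither does. In the first case $y$ is a base point of the pencil, and $D$ contains a zero and a pole of $\varphi$.

\st{(4.1)} {\it A base point $y$ is singular on $F(\lambda)$ if and only if $D$ consists of two distinct zeros and one marked pole of $\varphi$. It is then a node.}

\medskip
\bprf
Let $D$ contain $i$ distinct zeros and $j$ distinct poles, so that $i,j\geq1$ and $i+j\leq3$. Each zero is simple and not in $B$. Hence it contributes to $S_p\circ\pi$ one of the coordinates {\bf (3.1)}, with exponent one. Each pole contributes to $S_q\circ\pi$ a power of another coordinate. The exponent is two for a double pole and for a simple pole in $B$, that is, for a marked pole. Otherwise it is one. So the local equation of $F(\lambda)$ is
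\[
U\cdot\xi_1\cdots\xi_i=\eta_1^{\nu_1}\cdots\eta_j^{\nu_j},
\]
where $U$ is a unit and the $\xi$'s and $\eta$'s are distinct members of a system of coordinates.

If $i=1$, the derivative with respect to $\xi_1$ does not vanish at $y$, and the surface is smooth there. If $i=2$, then $j=1$ and the equation is $U\xi_1\xi_2=\eta_1^{\nu_1}$. This is a smooth point for $\nu_1=1$ and a node for $\nu_1=2$.
\eprf

\paragraph{5. Singular points.}
We turn to the points outside the base locus.

\st{(5.1)} {\it A point $y\in F(\lambda)$ which is not a base point is singular if and only if $D$ consists of three distinct marked points. It is then a node.}

\medskip
\bprf
At each point $a$ of $D$ we have $\varphi(a)\in\ci^*$. So we can choose the coordinate $t_a$ in such a way that $\varphi=\varphi(a)\exp(t_a^{k_a})$ near $a$. Since $\Phi(D)=\lambda$, a local equation of $F(\lambda)$ is the pull-back of
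\[
\log(\Phi/\lambda)=\sum_a P_a,
\]
where $P_a$ is the sum of the values of $t_a^{k_a}$ at the $m_a$ points near $a$. In the coordinates {\bf (3.1)} the function $P_a$ is:

\renewcommand{\arraystretch}{1.4}
\[
\begin{array}{l||c|c|c}
&a\mbox{ not marked}&a\in R&a\in B\\
\hline
m_a=1&e_{a,1}&e_{a,1}^2&z_a^2\\
m_a\geq2&e_{a,1}&e_{a,1}^2-2e_{a,2}&e_{a,1}
\end{array}
\]
\renewcommand{\arraystretch}{1.0}

\noindent
For the last entry, observe that only $e_{a,m_a}$ has been replaced by its square root, so $e_{a,1}$ is still a coordinate. Different points $a$ involve different coordinates, hence no linear terms cancel. The linear part of $\sum P_a$ therefore vanishes precisely when every $a$ is marked and has $m_a=1$. In this case $\sum P_a$ is the sum of the squares of the three coordinates.
\eprf

\noindent
We can now describe every surface of the pencil. Let $m$ be the sum of the weights of the marked poles. Put
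\[
T(\lambda):=\sum w(a)w(b)w(c),
\]
where the sum runs over the sets $\{a,b,c\}$ of three distinct marked points, none of them a pole, with $\varphi(a)\varphi(b)\varphi(c)=\lambda$.

\st{(5.2)} {\it For each $\lambda\in\ci^*$ the surface $F(\lambda)$ is reduced and irreducible, and all its singular points are nodes. Their number is}
\[
4m\binom n2+T(\lambda)\quad\mbox{if }|B|=4,\qquad\quad
\frac18\left(4m\binom n2+T(\lambda)\right)\quad\mbox{if }B=\emptyset .
\]

\bprf
By {\bf (4.1)} and {\bf (5.1)} the equation has only finitely many singular points, and they are nodes. A multiple component or two distinct components would give a curve of singular points.

Give the weight two also to the $n$ zeros of $\varphi$. The divisors $D$ which occur in {\bf (4.1)} and {\bf (5.1)} consist of three distinct points. The product of their three weights, summed over all these $D$, is $4m\binom n2+T(\lambda)$. If $|B|=4$, this product is $|\pi^{-1}(D)|$ by {\bf (2.1)}. If $B=\emptyset$, it is eight for every $D$.
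\eprf

\paragraph{6. Singular surfaces.}
For $d\geq2$ let $F_d(\lambda)$ be the pencil of degree $d$ which belongs to the pair
\[
(\varphi_d,\emptyset)\quad\mbox{if $d$ is odd},\qquad\quad(\varphi_n,B_n)\quad\mbox{if $d=2n$}.
\]
In the second case let $s$ be the number of points of $B_n$ which are not poles. By {\bf (1.2)} we have $s=4$ for $n$ even and $s=3$ for $n$ odd.

\st{(6.1)} {\it The numbers of nodes of the surfaces $F_d(\lambda)$, $\lambda\in\ci^*$, are:}

\renewcommand{\arraystretch}{1.6}
\[
\begin{array}{ll||c|c}
&&d=2r+1&d=2n\\
\hline
\mbox{on the base locus,}&\mbox{any }\lambda&r^2(2r+1)&2n^2(n-1)\\
\hline
\mbox{outside,}&\lambda=1&r^3+3\binom r3&n^3+\frac12(n-2)(n^2-4n+s)\\
&\lambda=\omega,\omega^2&3r\binom r2&\frac12n(3n^2-6n+s)\\
&\lambda^3\neq1&0&0
\end{array}
\]
\renewcommand{\arraystretch}{1.0}

\bprf
At a marked point which is not a pole the value of the function is a cube root of unity. This gives the last row. Three cube roots of unity have product $1$ if and only if they are all different or all equal. They have product $\lambda\in\{\omega,\omega^2\}$ if and only if they are $\varepsilon,\varepsilon,\lambda\varepsilon$ for some $\varepsilon$ with $\varepsilon^3=1$.

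Let $d=2r+1$. By {\bf (1.2)} there are $r$ marked points over each value in $\Sigma$. So {\bf (4.1)} gives $r\binom d2=r^2(2r+1)$ nodes, and {\bf (5.1)} gives the other entries of the first column.

Let $d=2n$. All points over $\Sigma$ are marked, and their weights are their multiplicities in the fibre. So $m=n$, and the base locus contains $4n\binom n2=2n^2(n-1)$ nodes. For $\varepsilon^3=1$ let $s_\varepsilon$ be the number of simple points over $\varepsilon$; then $\sum s_\varepsilon=s$. The weights in this fibre have the power sums
\[
\sum w=n,\qquad\sum w^2=2n-s_\varepsilon,\qquad\sum w^3=4n-3s_\varepsilon .
\]
By Newton's formulas their second and third elementary symmetric functions are
\[
\sigma_2(\varepsilon)=\frac{n^2-2n+s_\varepsilon}{2},\qquad
\sigma_3(\varepsilon)=\frac{n(n-2)(n-4)}{6}+\frac{(n-2)s_\varepsilon}{2}.
\]
Now $T(1)=n^3+\sum_\varepsilon\sigma_3(\varepsilon)$ and $T(\omega)=T(\omega^2)=n\sum_\varepsilon\sigma_2(\varepsilon)$. These are the entries of the second column.
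\eprf

\noindent
{\it Proof of the Theorem.} By {\bf (5.2)} the surface $F_d(1)$ has only nodes. By {\bf (6.1)} their number is
\[
\tfrac12(7r^3-r^2+2r)\ \mbox{ for }d=2r+1,\qquad
\tfrac12\bigl(7n^3-10n^2+(8+s)n-2s\bigr)\ \mbox{ for }d=2n.
\]
Substituting $r=\frac{d-1}2$, resp.\ $n=\frac d2$ and $s=4$ or $3$, we get $N(d)$.
\eprf

\noindent
For $d=2,3,4$ we find the $1$, $4$ and $16$ nodes of the quadric cone, the Cayley cubic and a Kummer quartic.

\paragraph{7. The surface of degree twelve.}
For $n=6$ we do not need elliptic functions. In an affine coordinate $u$ put
\[
\varphi(u):=\frac{4-(u^2+1)^3}{3(u^2+1)^2}.
\]
For $\varepsilon^3=1$ we have
\[
\varphi(u)-\varepsilon=-\frac{(u^2+1-\varepsilon)(u^2+1+2\varepsilon)^2}{3(u^2+1)^2},
\]
so the fibres over $\Sigma$ are:

\renewcommand{\arraystretch}{1.3}
\[
\begin{array}{l||c|c|c|c}
\mbox{value}&\infty&1&\omega&\omega^2\\
\hline
\mbox{double points}&\infty,\ \pm i&0,\ \pm\sqrt{-3}&\pm\sqrt{-1-2\omega}&\pm\sqrt{-1-2\omega^2}\\
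\mbox{simple points}&\mbox{none}&\mbox{none}&\pm\sqrt{\omega-1}&\pm\sqrt{\omega^2-1}
\end{array}
\]
\renewcommand{\arraystretch}{1.0}

\noindent
By Hurwitz's formula these ten double points are the whole ramification of $\varphi$. Hence $\varphi$ has the properties {\bf (1.2)} and we can take it as $\varphi_6$. The set $B=B_6$ consists of the roots of $u^4+3u^2+3$. The nodes of $F_{12}(1)$ lie over the following divisors, where in the last three rows the product of the values of $\varphi$ has to be $1$:

\renewcommand{\arraystretch}{1.3}
\[
\begin{array}{l|c|c|c}
D&\mbox{number of divisors}&|\pi^{-1}(D)|&\mbox{nodes}\\
\hline
\mbox{two zeros, one pole}&15\cdot3=45&8&360\\
\mbox{three points of }R&3\cdot2\cdot2+1=13&8&104\\
\mbox{two points of $R$, one of }B&4\cdot(6+1)=28&4&112\\
\mbox{one point of $R$, two of }B&4\cdot3+2\cdot2=16&2&32\\
\hline
\mbox{total}&&&608
\end{array}
\]
\renewcommand{\arraystretch}{1.0}

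\noindent
Three points of $B$ never give the product $1$.

To write down the equation we introduce the quadrics
\[
\begin{array}{l}
g_0:=x_0^2-3x_2^2-6x_1x_3+9x_3^2,\\
g_1:=2x_0x_1-6x_2x_3,\\
g_2:=x_1^2+2x_0x_2-3x_2^2-6x_1x_3+6x_3^2,\\
g_3:=2x_0x_3+2x_1x_2-6x_2x_3
\end{array}
\]
and the quartics
\[
\begin{array}{l}
c_0:=(g_0-g_2)^2+(g_1-g_3)^2,\\
c_1:=2g_2(g_0-g_2)+2g_3(g_1-g_3)-(g_1-g_3)^2,\\
c_2:=g_2^2+g_3^2-2g_3(g_1-g_3),\\
c_3:=-g_3^2.
\end{array}
\]

\st{(7.1)} {\it The surface of degree $12$
\[
(c_0+4c_3)^3+4c_1^3+16c_2^3-12c_1c_2(c_0+4c_3)-27\lambda\,c_0^2c_3=0
\]
has $608$ nodes for $\lambda=1$. It has $588$ nodes for $\lambda=\omega,\omega^2$ and $360$ nodes for any other $\lambda\in\ci^*$. In each case there are no further singularities.}

\medskip
\bprf
By {\bf (5.2)} and {\bf (6.1)} it suffices to identify this surface with $F_{12}(\lambda)$. Put $h(u)=\sum x_iu^i$. The values $y_j=h(b_j)$ at the four points of $B$ are linear coordinates on $\pitr$. The remainder of $h^2$ modulo $u^4+3u^2+3$ is $g(u)=\sum g_iu^i$. Thus $g(b_j)=y_j^2$, and $h\mapsto g$ is the map $\pi$.

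Next, $g(u)g(-u)=G(u^2+1)$ with $G(X)=\sum c_iX^i$. On the open set $g_3\neq0$ let $a_1,a_2,a_3$ be the roots of $g$. Then $G$ has the roots $X_i=a_i^2+1$. Take for $p$ and $q$ the numerator and denominator of $\varphi$, as forms of degree six. Since $g_3^6=-c_3^3$, we get
\[
-S_p=c_3^3\prod_i(4-X_i^3)=\prod_{\rho^3=4}G(\rho),\qquad
-S_q=27c_3^3(X_1X_2X_3)^2=27c_0^2c_3 .
\]
Finally $G(\rho)=(c_0+4c_3)+c_1\rho+c_2\rho^2$. The product of these three values is $(c_0+4c_3)^3+4c_1^3+16c_2^3-12c_1c_2(c_0+4c_3)$.
\eprf

\paragraph{8. Comparison with lower and upper bounds.}
Put
\[
M(d):=\binom d2\left\lfloor\frac d2\right\rfloor+\left(\frac{d^2}3-d+1\right)\left\lfloor\frac{d-1}2\right\rfloor .
\]
For $3\,|\,d$ this is the number of nodes in \cite{escudero}. The number in \cite{chmutov} is smaller than $M(d)$: the factor $\frac{d^2}3-d+1$ has to be replaced by $\frac{d^2}{3}-d$ if $3\,|\,d$, and by $\frac{d^2+2}3-d$ otherwise.

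\st{(8.1)} {\it We have $N(d)>M(d)$ for all $d\geq11$.}

\medskip
\bprf
From {\bf (6.1)} and $s\geq3$ we get
\[
N(2r+1)-M(2r+1)=\tfrac16r(r-1)(r-4),
\]
\[
N(2n)-M(2n)\geq\tfrac16(n-1)(n^2-3n+12).
\]
The right sides are positive for $r\geq5$, resp.\ $n\geq2$.
\eprf

\noindent
No other choice of the admissible pair improves the leading term:

\st{(8.2)} {\it For every admissible pair and every $\lambda\in\ci^*$, the surface $F(\lambda)$ has at most $\frac7{16}d^3$ nodes, where $d$ is its degree.}

\medskip
\bprf
By Hurwitz's formula $|R|=2n-2$, so the marked points have total weight at most $4n$. In one fibre of $\varphi$ they have total weight at most $n$; in particular $0\leq m\leq n$. In a triple counted by $T(\lambda)$, two points determine the fibre of the third. Counting ordered triples we find $6T(\lambda)\leq n(4n-m)^2$, hence
\[
4m\binom n2+T(\lambda)\leq 2mn^2+\frac{n(4n-m)^2}{6}.
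\]
The right side is convex in $m$. It equals $\frac83n^3$ for $m=0$ and $\frac72n^3$ for $m=n$, so it is at most $\frac72n^3$. The assertion follows from {\bf (5.2)}.
\eprf

\noindent
Whether $\mu(d)/d^3$ converges, and whether Miyaoka's constant $\frac49$ can be approached by other surfaces, remains open.

\end{document}
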